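\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\crs}{\operatorname{cr}}

\begin{document}

\title{\bf Triangulated manifolds with no linear embedding in twice their dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\hrule\bigskip
\noindent{\bf Abstract}

\smallskip
{\small Every closed $d$-manifold embeds in $\RR^{2d}$. It is an old question whether every triangulation of it does so with all simplices flat. The first case is that of triangulated surfaces in $\RR^4$.

We show that the answer is negative for every $d\geq2$. Our examples are stacked manifolds of bounded vertex degree, obtained by prescribing a dual graph and one subtree for each vertex. They have no linear immersion in $\RR^{2d-1}$ either, and the proportion of pairs of facets that must cross in $\RR^{2d}$ comes arbitrarily close to the largest value possible for any $d$-complex. It follows that every surface of large genus, and every closed PL manifold of dimension $d\geq3$, has a triangulation with no linear embedding in $\RR^{2d}$. For surfaces there are also vertex-minimal examples.}

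\bigskip
\noindent{\small{\em MSC 2020:} 57Q15, 57Q35, 52B70, 05C80.

\noindent{\em Keywords:} Linear embedding; Polyhedral surface; Stacked manifold; Crossing number; Order type.}
\bigskip\hrule

\section{Introduction}

A triangulation describes a space by a finite list of simplices. To turn this list into a geometric object, one chooses a point of Euclidean space for each vertex and fills in the simplices by taking convex hulls. If no unwanted intersections appear, the result is a {\em linear embedding}.

For a $d$-dimensional complex, points in general position in $\RR^{2d+1}$ always work. In $\RR^{2d}$ there are topological obstructions, but by classical theorems of van Kampen \cite{vK} and Whitney they vanish for manifolds. Whitney also showed that smooth $d$-manifolds, $d\geq2$, immerse in $\RR^{2d-1}$. These proofs bend the manifold freely. A linear map has only the positions of the vertices at its disposal.

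Gr\"unbaum \cite{Gr} conjectured that a $d$-complex which embeds in $\RR^{2d}$ also embeds there linearly. Brehm and Sarkaria \cite{BSa} refuted this for general complexes. The case of manifolds is the subject of this paper:
\begin{quote}
{\em Does every triangulated closed $d$-manifold embed linearly in $\RR^{2d}$? In particular, does every triangulated surface embed linearly in $\RR^4$?}
\end{quote}
We refer to \cite{BW,BSc} for surveys of such realisation problems. To our knowledge the situation has been as follows.

\begin{itemize}
\item Triangulated $2$-spheres embed linearly in $\RR^3$ by Steinitz's theorem, and so do triangulated tori \cite{ABE}. Triangulated projective planes embed linearly in $\RR^4$ \cite{BSd}.
\item For surfaces, the negative results concern $\RR^3$. They include Brehm's M\"obius strip \cite{Br}, Klein bottles with no linear immersion \cite{Ce}, and orientable surfaces of every genus at least five with no linear embedding, found with computer assistance \cite{BG,Sc}.
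\item In $\RR^{2d}$, the known negative results concern complexes that are not manifolds. Besides \cite{BSa}, Newman and Pavelka \cite{NP} showed by counting order types that even sparse random complexes have no linear embedding.
\end{itemize}

The work of Newman and Pavelka suggests looking for a manifold whose facets resemble random sets of vertices. This conflicts with the requirement that the facets around each vertex fit together to form a ball. We resolve the conflict with a construction of Burton, Datta, Singh and Spreer \cite{BDSS}, which builds on work of Datta and Singh \cite{DS}. They describe a handlebody by its dual graph, a spiderweb of rings and radial paths, together with one subtree for each vertex. Their rings are given by translations of $\mathbb{Z}_n$, chosen so that any two subtrees meet, and their aim is to find tight triangulations. We keep the shape of the graph and of the subtrees, but let each ring follow an arbitrary permutation. The subtrees still guarantee a manifold, and random permutations distribute its facets evenly.

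This answers the question negatively in every dimension $d\geq2$, in a strong form (Theorem~\ref{thm:main}). The examples are stacked and have bounded vertex degree. No fixed positive proportion of their facets can be embedded linearly in $\RR^{2d}$, and they cannot be linearly immersed in $\RR^{2d-1}$. Their crossing number in $\RR^{2d}$ is within a factor $1-\varepsilon$ of an upper bound that holds for all $d$-complexes with the same number of facets. In Section~\ref{ssec:further} we obtain non-embeddable triangulations of all surfaces of large genus and of all closed PL manifolds of dimension at least three, including spheres. We also obtain neighbourly examples in dimension two.

Two further ideas come from earlier work. Playing an evenly distributed hypergraph against a geometric regularity lemma is the method of Fox, Gromov, Lafforgue, Naor and Pach \cite{FGLNP}. Placing a sparse hypergraph inside a triangulation of a given manifold is the method of Lee and Nevo \cite{LN}, who used it to study chromatic numbers. Non-embeddability alone can also be approached by combining \cite{LN} with the counting in \cite{NP}, although we have not seen this recorded. That route adds uncontrolled vertices and facets, so it does not give stacked examples or the sharp crossing number.

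\section{Preliminaries}

\subsection{Simplicial complexes and stacked manifolds}

Complexes are finite, and $f_d(X)$ is the number of $d$-faces of $X$. In a pure complex the maximal faces are {\em facets} and the faces of codimension one are {\em ridges}. The {\em dual graph} has one node for each facet, and joins two nodes if their facets share a ridge. The {\em degree} of a vertex is the number of edges containing it. A complex is {\em neighbourly} if any two vertices span an edge.

A {\em stacked ball} is obtained from a simplex by repeatedly gluing a simplex with one new vertex onto a boundary ridge. Its dual graph is the tree that records these gluings. Let $\overline{\mathcal K}(d+1)$ be the class of complexes whose vertex links are stacked $d$-balls. Each member $N$ is a combinatorial $(d+1)$-manifold with boundary, and all its faces of dimension at most $d-1$ lie in $\partial N$. The closed $d$-manifold $\partial N$ is called {\em stacked}.

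\begin{prop}[Datta--Murai \cite{DM}]\label{prop:DM}
For $d\geq2$, a connected closed stacked $d$-manifold is a sphere or a connected sum of $S^{d-1}$-bundles over the circle.
\end{prop}

\subsection{Linear maps and crossings}

A {\em linear map} from $X$ to $\RR^m$ is a map that is affine on each face. It is an {\em embedding} if it is injective, and an {\em immersion} if it is locally injective. The latter is equivalent to being injective on the closed star of every vertex. Both properties survive small perturbations of the vertices. We may therefore assume that the vertices are in {\em general position}, meaning that any $m+1$ of them are affinely independent. For a $d$-complex, such a map is always an embedding if $m=2d+1$, and an immersion if $m=2d$.

Any $m+2$ points in general position have a unique affine dependence up to scaling, and none of its coefficients vanishes. The signs of the coefficients give the {\em Radon partition}, the unique partition into two sets whose convex hulls meet. It is {\em balanced} if the sizes of the two sets differ by at most one. The following fact is standard.

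\begin{lemma}\label{lem:radon}
Among any $m+3$ points in general position in $\RR^m$, some $m+2$ have a balanced Radon partition.
\end{lemma}

\begin{proof}
The affine dependences form a plane, and each non-zero one has at most one vanishing coefficient. Take a dependence with no vanishing coefficient and rotate it in this plane to its negative. The coefficients change sign one at a time, so the number of positive ones moves in unit steps from some $a$ to $m+3-a$. If $m=2d$, some step joins the values $d+1$ and $d+2$. If $m=2d-1$, some step begins or ends at $d+1$. At that step, the points with non-zero coefficient have a balanced Radon partition.
\end{proof}

Two disjoint $d$-faces {\em cross} under a general position map to $\RR^{2d}$ if their images meet, that is, if they form the Radon partition of their $2d+2$ vertices. Such a map is an embedding exactly when there is no crossing. Let $\crs(X)$ be the least number of crossing pairs over all these maps.

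For $n\geq2d+3$, let $\gamma_d(n)$ be the least proportion of crossing pairs among all pairs of disjoint $d$-simplices spanned by $n$ points in general position in $\RR^{2d}$. Averaging over subsets shows that $\gamma_d(n)$ is non-decreasing in $n$. Put
$$\gamma_d=\lim_{n\to\infty}\gamma_d(n).$$

\begin{lemma}\label{lem:upper}
We have $\gamma_d>0$, and $\crs(X)\leq\gamma_d\binom{f_d(X)}{2}$ for every $d$-complex $X$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:radon} gives $\gamma_d(2d+3)>0$. For the second claim, map the vertices of $X$ by a random injection into a point set attaining $\gamma_d(n)$, with $n$ large. Each pair of disjoint $d$-faces crosses with probability $\gamma_d(n)\leq\gamma_d$.
\end{proof}

\subsection{Results from the literature}

The {\em order type} of a sequence of points in general position in $\RR^m$ records the orientation of each $(m+1)$-tuple. It determines all Radon partitions. Call an ordered tuple of $m+2$ pairwise disjoint sets {\em homogeneous} if all ways of choosing one point from each set give the same order type. The next statement is the regularity lemma for semi-algebraic relations, applied to orientations.

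\begin{theorem}[Fox--Gromov--Lafforgue--Naor--Pach \cite{FGLNP}; see also \cite{FPS}]\label{thm:reg}
For every $m$ and $\delta>0$ there is an $r_0$ with the following property. Every sufficiently large finite set in general position in $\RR^m$ can be split into $r$ parts, where $1/\delta\leq r\leq r_0$, such that the sizes of the parts differ by at most one and all but at most $\delta r^{m+2}$ of the ordered $(m+2)$-tuples of parts consist of distinct parts and are homogeneous.
\end{theorem}

\begin{theorem}[van Kampen \cite{vK}]\label{thm:vk}
Every continuous map from the join of $d+1$ three-point sets to $\RR^{2d}$ sends some two disjoint faces to intersecting sets.
\end{theorem}

The remaining results are needed only in Section~\ref{ssec:further}.

\begin{theorem}[Adiprasito--Pat\'akov\'a \cite{AP}]\label{thm:AP}
If a finite complex $X$ has a PL embedding in a closed PL manifold, then this manifold has a PL triangulation containing $X$ as a subcomplex.
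\end{theorem}

\begin{theorem}[Adiprasito \cite{Ad}; see also \cite{AH}]\label{thm:Ad}
A $2$-complex $X$ with a PL embedding in $\RR^4$ satisfies $f_2(X)\leq4f_1(X)$.
\end{theorem}

\begin{theorem}[Goodman--Pollack \cite{GP}]\label{thm:GP}
For fixed $m$, there are $n^{O(n)}$ order types of $n$ labelled points in general position in $\RR^m$.
\end{theorem}

\begin{theorem}[Grannell--Knor \cite{GK}]\label{thm:GK}
There is a constant $a>0$ such that, for infinitely many $n$, there are at least $n^{an^2}$ non-isomorphic neighbourly triangulated surfaces with $n$ vertices.
\end{theorem}

\subsection{The complex $\mathcal K(G,\mathcal T)$}

Let $G$ be a graph and let $\mathcal T=\{T_v\}_{v\in V}$ be a family of subtrees of $G$. As in \cite{DS,BDSS}, a node $u$ determines the set $\hat u=\{v\in V:u\in T_v\}$, and $\mathcal K(G,\mathcal T)$ is the complex with these sets as facets. The criterion used in those papers requires any two trees to meet. We need a version without that requirement.

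\begin{lemma}\label{lem:criterion}
Suppose that the following hold.
\begin{enumerate}[(i)]
\item Each set $\hat u$ has $d+2$ elements.
\item For adjacent nodes $u,u'$, the set $\hat u\setminus\hat u'$ is a single vertex. For fixed $u$, different neighbours $u'$ give different vertices.
\item Each $T_v$ has a root with the following property. The vertices in $\hat u'\setminus\hat u$, taken over all edges $uu'$ of $T_v$ directed away from the root, are distinct and lie outside the facet of the root.
\end{enumerate}
Then $\mathcal K(G,\mathcal T)\in\overline{\mathcal K}(d+1)$, and its dual graph is $G$.
\end{lemma}

\begin{proof}
Add the facets of $T_v$ one at a time, each after its parent. By (iii), each brings a new vertex. By induction the part already built is a stacked ball whose dual graph is the corresponding part of $T_v$. Hence, by (ii), the ridge shared by the new facet and its parent is a boundary ridge of that ball, and the induction continues. All the gluing ridges contain $v$, so the link of $v$ is a stacked $d$-ball with dual graph $T_v$.

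Two nodes whose facets coincide or share a ridge lie in a common $T_v$. They are therefore equal or adjacent, respectively. Conversely, the facets of adjacent nodes share a ridge by (ii).
\end{proof}

\section{Constructing stacked manifolds with evenly distributed facets}

From now on $d\geq2$, $q=d+1$ and $V=\{1,\dots,n\}$. The property we aim for is the following.

\begin{defn}
Let $X$ be a pure $d$-complex with vertices in $V$. Pairwise disjoint sets $U_1,\dots,U_q\subseteq V$ {\em support} a facet if it has one vertex in each of them. Let $e(U_1,\dots,U_q)$ be the number of such facets. We call $X$ {\em $\eta$-uniform} if, for all such sets,
$$\left|\frac{e(U_1,\dots,U_q)}{f_d(X)}-q!\prod_{j=1}^q\frac{|U_j|}{n}\right|\leq\eta .$$
\end{defn}

\subsection{A family of dual graphs}

Let $k\geq1$ and let $\pi=(\pi_0,\dots,\pi_k)$ be permutations of $V$. Let $S(\pi)$ be the multigraph on $V$ with one edge joining $x$ to $\pi_ix$ for each pair $(i,x)$. A cycle is {\em short} if its length is at most $4q$. Loops and double edges count as cycles. We call $\pi$ {\em admissible} if $S(\pi)$ is connected and has no short cycle. In that case:
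\begin{equation}\label{eq:words}
\text{distinct reduced words of length at most $2q$ in the $\pi_i^{\pm1}$ send each $x$ to distinct points.}
\end{equation}

For admissible $\pi$, the graph $G(\pi)$ has nodes $u_\ell(x)$, where $x\in V$ and the {\em level} $\ell$ satisfies $0\leq\ell\leq qk$. Its edges are
\begin{enumerate}[(i)]
\item the {\em ring edges} $u_{qi}(x)\,u_{qi}(\pi_ix)$, for $0\leq i\leq k$, and
\item the {\em radial edges} $u_\ell(x)\,u_{\ell+1}(x)$, for $0\leq\ell<qk$.
\end{enumerate}
This graph is connected. If each $\pi_i$ is a translation of $\mathbb Z_n$ by a unit, the same formulas give the spiderweb graph of \cite{BDSS}.

\subsection{Families of subtrees}

Let $s$ be the permutation of $\{1,\dots,q\}$ that exchanges $q-1$ and $q$ and fixes the other elements.

\begin{defn}\label{def:tree}
For $v\in V$, the subgraph $T_v$ consists of the following paths.
\begin{enumerate}[(i)]
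\item The radial path $u_0(v),u_1(v),\dots,u_{qk}(v)$.
\item For $0\leq i\leq k$, the ring path $u_{qi}(v),u_{qi}(\pi_i^{-1}v),\dots,u_{qi}(\pi_i^{-q}v)$.
\item For $i<k$ and $1\leq a\leq q$, the radial path with $a-1$ edges going up in level from $u_{qi}(\pi_i^{-a}v)$.
\item For $i>0$ and $1\leq a\leq q$, the radial path with $q-s(a)$ edges going down in level from $u_{qi}(\pi_i^{-a}v)$.
\end{enumerate}
\end{defn}

By \eqref{eq:words}, the points $v$ and $\pi_i^{-a}v$ are all distinct. The paths in (iii) and (iv) stop before the next ring. Hence $T_v$ is a tree. Reading off which trees contain a given node, we find
\begin{equation}\label{eq:facet}
\hat u_{q(i-1)+j}(x)=\{x\}\cup\{\pi_{i-1}^{a}x: j<a\leq q\}\cup\{\pi_i^{s(a)}x:1\leq a\leq j\}
\end{equation}
for $1\leq i\leq k$ and $0\leq j\leq q$. In particular, $\hat u_{qi}(x)=\{x,\pi_ix,\dots,\pi_i^qx\}$. We write
$$N(\pi)=\mathcal K\bigl(G(\pi),\{T_v\}_{v\in V}\bigr),\qquad M(\pi)=\partial N(\pi).$$

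\subsection{The construction principle}

\begin{theorem}\label{thm:construction}
Let $\pi$ be admissible. Then $M(\pi)$ is a connected closed stacked $d$-manifold with vertex set $V$, and:
\begin{enumerate}[(a)]
\item every vertex has degree $q((q+1)k+2)$;
\item every facet shares an edge with fewer than $C$ other facets, where $C$ depends only on $d$;
\item $M(\pi)$ is orientable if $d$ is even.
\end{enumerate}
\end{theorem}

\begin{proof}
We check the conditions of Lemma~\ref{lem:criterion}.

\medskip\noindent{\em Each facet has $d+2$ vertices.} This follows from \eqref{eq:words} and \eqref{eq:facet}.

\medskip\noindent{\em Different neighbours omit different vertices.} At $u_{qi}(x)$, the two ring neighbours omit $x$ and $\pi_i^qx$. The upper neighbour, if present, omits $\pi_ix$, and the lower neighbour, if present, omits $\pi_i^{q-1}x$. These vertices are distinct because $q\geq3$. At $u_{q(i-1)+j}(x)$ with $0<j<q$, the two neighbours omit $\pi_{i-1}^{j+1}x$ and $\pi_i^{s(j)}x$.

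\medskip\noindent{\em Each step in a tree brings a new vertex.} Root $T_v$ at $u_0(v)$, whose facet consists of $v$ and the $\pi_0^av$ with $1\leq a\leq q$. Along the four kinds of path in Definition~\ref{def:tree}, the vertices gained have the forms
$$\pi_i^{a}v\ \ (i\geq1),\qquad \pi_i^{-a}v,\qquad \pi_{i+1}^{b}\pi_i^{-a}v,\qquad \pi_{i-1}^{b}\pi_i^{-a}v,$$
with $1\leq a,b\leq q$. No word occurs twice. By \eqref{eq:words}, these vertices are distinct and lie outside the root facet.

\medskip
Thus $N(\pi)\in\overline{\mathcal K}(d+1)$, with connected dual graph $G(\pi)$. As $d\geq2$, all vertices and edges of $N(\pi)$ lie in $M(\pi)$. Hence $M(\pi)$ is connected.

The tree $T_v$ has $qk+q(k+1)+2k\binom q2$ edges. Each brings one neighbour of $v$, and the root facet contains $q$ more. This gives (a).

If $vw$ is an edge, then $w=\omega v$ for a unique non-empty reduced word $\omega$ of length at most $2q$. Choose $\pi_i$ occurring in $\omega$. By \eqref{eq:facet}, every facet of $N(\pi)$ containing $vw$ has a level $\ell$ with $|\ell-qi|<q$. The tree $T_v$ has $q+1$ nodes on each level. So the number of facets containing $vw$ is bounded in terms of $d$, which gives (b).

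For (c), orient $\hat u_0(x)$ as $\langle x,\pi_0x,\dots,\pi_0^qx\rangle$, and extend the orientation coherently along each radial path. The rule for doing so does not depend on $x$. Hence $\hat u_{qi}(x)$ receives the orientation $\epsilon_i\langle x,\pi_ix,\dots,\pi_i^qx\rangle$, with a sign $\epsilon_i$ independent of $x$. The ridge $\langle\pi_ix,\dots,\pi_i^qx\rangle$ then has incidence number $\epsilon_i$ in $\hat u_{qi}(x)$, and $(-1)^q\epsilon_i$ in $\hat u_{qi}(\pi_ix)$. If $d$ is even, these are opposite. So $N(\pi)$ is orientable, and so is its boundary.
\end{proof}

\subsection{Choosing the permutations}

The facets of $M(\pi)$ arise from the sets \eqref{eq:facet} by deleting a vertex that no neighbouring node omits. They therefore fall into {\em types}. A type is a $q$-tuple $(w_1,\dots,w_q)$ of distinct words of the form $\pi_i^a$ with $0\leq a\leq q$, and it contributes the $n$ facets $\{w_1x,\dots,w_qx\}$, $x\in V$. The list of types depends only on $d$ and $k$. If there are $t$ types, then $f_d(M(\pi))=tn$. Every level not divisible by $q$ contributes $q-1$ types, so $t\geq k$. Each $\pi_i$ occurs in at most $2q(q+1)$ types.

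\begin{theorem}\label{thm:uniform}
For every $d\geq2$ and $\eta>0$ there is a $k$ such that, for all sufficiently large $n$, some admissible $\pi=(\pi_0,\dots,\pi_k)$ makes $M(\pi)$ $\eta$-uniform.
\end{theorem}

\begin{proof}
Let $U=(U_1,\dots,U_q)$ be pairwise disjoint sets. For arbitrary $\pi$, let $e_\pi(U)$ count the pairs of a type and a point $x$ for which $w_1x,\dots,w_qx$ lie one in each $U_j$. For admissible $\pi$ this is the number of facets supported by $U$.

A {\em switch} exchanges two values $\pi_ix$ and $\pi_iy$. For each type involving $\pi_i$, it affects at most $2q^2$ starting points. Hence it changes $e_\pi(U)$ by at most $L=4q^3(q+1)$. Fix $k$ with
$$\eta^2k>36L^2\ln(q+1),$$
and choose $\pi_0,\dots,\pi_k$ independently and uniformly at random. All asymptotics are for $n\to\infty$.

\medskip\noindent{\em Expectation.} Let $\omega$ be a reduced word of length $\ell\geq1$. Follow its letters from a point $x$, revealing values of the permutations only when they are needed. Until the walk first revisits a point, each step uses an unrevealed value, and it hits a visited point with probability at most $\ell/(n-\ell)$. Therefore
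\begin{equation}\label{eq:fix}
\Pr(\omega x=x)\leq \ell^2/(n-\ell).
\end{equation}
For a given type and uniformly random $x$, the points $w_1x,\dots,w_qx$ are thus distinct with probability $1-O(1/n)$. Their joint distribution is invariant under relabelling $V$. So, given that they are distinct, they form a uniformly random tuple of distinct points. Uniformly in $U$, we obtain
$$\frac{\mathbb E\,e_\pi(U)}{tn}=q!\prod_j\frac{|U_j|}{n}+O(1/n).$$

\medskip\noindent{\em Concentration.} Reveal the $(k+1)n$ values of the permutations one at a time. The conditional distributions for two outcomes of one step can be coupled by a single switch. The resulting martingale has differences at most $L$. Since $t\geq k$, Azuma's inequality gives
$$\Pr\bigl(|e_\pi(U)-\mathbb E\,e_\pi(U)|\geq\eta tn/3\bigr)\leq2\exp\left(-\frac{\eta^2kn}{36L^2}\right).$$
There are at most $(q+1)^n$ choices of $U$. By the choice of $k$, with probability tending to one, no $U$ has a deviation this large.

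By \eqref{eq:fix}, the expected number of short cycles in $S(\pi)$ is $O(1)$. The number of components of $S(\pi)$ is at most the number of cycles of $\pi_0$, whose expectation is at most $1+\ln n$. We may therefore fix $\pi$ with no large deviation, at most $\sqrt n$ short cycles, and at most $\sqrt n$ components.

\medskip\noindent{\em Removing short cycles.} Suppose that the edge $(i,x)$ lies on a short cycle. Since $S(\pi)$ has bounded degree and few short cycles, there is a point $y$ at distance more than $4q+2$ from $x$ which lies on no short cycle. Switch $\pi_ix$ and $\pi_iy$. This destroys a short cycle.

It also creates none. A short cycle using exactly one new edge would contain an old path of length less than $4q$ from $\{x,\pi_ix\}$ to $\{y,\pi_iy\}$, contrary to the choice of $y$. A short cycle using both new edges would contain either such a path or an old path from $y$ to $\pi_iy$. In the latter case $y$ was on a short cycle before the switch. Hence at most $\sqrt n$ switches remove all short cycles, and $O(\sqrt n)$ components remain.

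\medskip\noindent{\em Joining components.} Choose $x$ and $y$ in different components, and switch $\pi_0x$ and $\pi_0y$. Both removed edges lie on cycles, so the two components merge. By the argument just given, no short cycle appears.

\medskip
After $O(\sqrt n)$ switches in total, $\pi$ is admissible and each $e_\pi(U)$ has changed by $O(\sqrt n)$. For large $n$, the complex $M(\pi)$ is therefore $\eta$-uniform.
\end{proof}

\section{Results}

\subsection{Stacked manifolds with no linear embedding}

In the next three lemmas, $X$ is a pure $\eta$-uniform $d$-complex on $V$ with $F$ facets. Each lemma holds once $\eta$ is small enough and $n$ is large enough, in terms of $d$ and, where it appears, $\varepsilon\in(0,1)$.

The proofs begin in the same way. We identify $V$ with a point set in general position, and apply Theorem~\ref{thm:reg} with a small $\delta$ depending only on $d$ and $\varepsilon$. This gives $r\leq r_0$ parts. We take $\eta\leq\delta r_0^{-q}/2$. For large $n$, any $q$ distinct parts then satisfy
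\begin{equation}\label{eq:parts}
(1-\delta)\,q!\,r^{-q}F\ \leq\ e(U_1,\dots,U_q)\ \leq\ (1+\delta)\,q!\,r^{-q}F .
\end{equation}

\begin{lemma}\label{lem:cross}
We have $\crs(X)\geq(\gamma_d-\varepsilon)\binom F2$.
\end{lemma}

\begin{proof}
Let $V\subset\RR^{2d}$ be in general position. Call an ordered $2q$-tuple of points {\em crossing} if its Radon partition separates the first $q$ entries from the last $q$. There are at least $(\gamma_d-o(1))n^{2q}$ crossing tuples.

Let $\mathcal C$ be the set of homogeneous $2q$-tuples of parts whose transversals are crossing. The number of crossing tuples of points is at most $(|\mathcal C|+\delta r^{2q})\lceil n/r\rceil^{2q}$. Hence $|\mathcal C|\geq(\gamma_d-2\delta)r^{2q}$ for large $n$.

For a member of $\mathcal C$, every facet supported by its first half crosses every facet supported by its second half. An ordered pair of facets arises in this way from at most $(q!)^2$ members of $\mathcal C$. By \eqref{eq:parts}, the number of ordered crossing pairs of facets is at least
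$$(\gamma_d-2\delta)(1-\delta)^2F^2\geq(\gamma_d-4\delta)F^2 .$$
Take $\delta=\min(\varepsilon,\gamma_d)/4$.
\end{proof}

\begin{lemma}\label{lem:hereditary}
No subcomplex of $X$ with at least $\varepsilon F$ $d$-faces has a linear embedding in $\RR^{2d}$.
\end{lemma}

\begin{proof}
Let $Y$ be such a subcomplex, and let $V\subset\RR^{2d}$ be in general position. We find a crossing in $Y$.

Summing the lower bound in \eqref{eq:parts}, and using $r\geq1/\delta$, we see that at least $(1-(q^2+1)\delta)F$ facets of $X$ have their vertices in distinct parts. For small $\delta$, these include at least $\varepsilon F/2$ facets of $Y$. Let $R$ be the set of ordered $q$-tuples of distinct parts that support a facet of $Y$. The upper bound in \eqref{eq:parts} gives $|R|\geq\varepsilon r^q/4$.

Consider arrays of parts with $q$ rows and three columns, such that every choice of one entry from each row belongs to $R$. Applying H\"older's inequality once for each row shows that there are at least $(\varepsilon/4)^{3^q}r^{3q}$ such arrays. On the other hand, at most $(3q)^{2q}\delta r^{3q}$ arrays have $2q$ positions whose entries fail to be distinct and homogeneous. For small $\delta$, some array of the first kind is not of the second kind.

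Choose one point from each of its $3q$ parts. These points define a linear map of the join of $q$ three-point sets, one set for each row. By Theorem~\ref{thm:vk}, two disjoint faces of the join meet, and by general position both have dimension $d$. Each of the two corresponding tuples of parts supports a facet of $Y$. By homogeneity these two facets cross.
\end{proof}

\begin{lemma}\label{lem:immersion}
The complex $X$ has no linear immersion in $\RR^{2d-1}$.
\end{lemma}

\begin{proof}
Let $V\subset\RR^{2d-1}$ be in general position. By Lemma~\ref{lem:radon} and averaging, a proportion at least $1/(2d+2)$ of its $(2d+1)$-subsets have a balanced Radon partition. For small $\delta$, there is therefore a homogeneous tuple of parts
$$(U_0,U_1,\dots,U_d,W_1,\dots,W_d)$$
whose Radon partition separates the first $d+1$ entries from the last $d$.

Let $B$ be the set of $v\in U_0$ for which $\{v\},U_1,\dots,U_d$ support no facet. Then $e(B,U_1,\dots,U_d)=0$, and $\eta$-uniformity gives $|B|<|U_0|/2$. The same holds with the $W_j$ in place of the $U_j$. So some $v\in U_0$ lies in facets $\{v\}\cup\alpha$ and $\{v\}\cup\beta$, where $\alpha$ is a transversal of $U_1,\dots,U_d$ and $\beta$ is a transversal of $W_1,\dots,W_d$. The disjoint faces $\{v\}\cup\alpha$ and $\beta$ form a Radon partition, so their images meet. Hence the map is not injective on the star of $v$.
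\end{proof}

\begin{theorem}\label{thm:main}
For every $d\geq2$ and $\varepsilon\in(0,1)$ there is a constant $D$ with the following property. For all sufficiently large $n$, there is a connected closed stacked $d$-manifold $M$ with $n$ vertices, all of degree $D$, such that:
\begin{enumerate}[(a)]
\item $M$ has no linear embedding in $\RR^{2d}$, and neither does any subcomplex containing a proportion at least $\varepsilon$ of its facets;
\item $M$ has no linear immersion in $\RR^{2d-1}$;
\item $(\gamma_d-\varepsilon)\binom{f_d(M)}2\leq\crs(M)\leq\gamma_d\binom{f_d(M)}2$.
\end{enumerate}
The manifold $M$ is a connected sum of $S^{d-1}$-bundles over the circle, and it is orientable if $d$ is even.
\end{theorem}

\begin{proof}
Choose $\eta$ small enough for Lemmas~\ref{lem:cross}--\ref{lem:immersion}, and let $M=M(\pi)$ be given by Theorem~\ref{thm:uniform}. These lemmas and Lemma~\ref{lem:upper} give (a)--(c). The dual graph of $N(\pi)$ has cycles, so the handlebody $N(\pi)$ is not a ball and its boundary is not a sphere. The remaining statements follow from Theorem~\ref{thm:construction} and Proposition~\ref{prop:DM}.
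\end{proof}

The dimensions in (a) and (b) cannot be increased, by general position. By Lemma~\ref{lem:upper}, the constant $\gamma_d$ in (c) is the largest possible even among arbitrary $d$-complexes. Part (a) also shows that a subdivision of $M$ which embeds linearly in $\RR^{2d}$ must subdivide all but a proportion $\varepsilon$ of the facets.

\subsection{Further examples}\label{ssec:further}

\begin{theorem}\label{thm:surfaces}
Every closed surface of sufficiently large genus, orientable or not, has a triangulation with no linear embedding in $\RR^4$ and no linear immersion in $\RR^3$.
\end{theorem}

\begin{proof}
Let $\eta$ be small enough for Lemmas~\ref{lem:hereditary} and \ref{lem:immersion}, with $d=2$ and $\varepsilon=1/2$. Fix a large $\eta/2$-uniform surface $M(\pi)$. It is orientable, say of genus $g_0$. After one triangle is removed it is still $\eta$-uniform, so the two lemmas apply to what remains. Connected sums along this triangle give every orientable surface of genus greater than $g_0$, and every non-orientable surface with more than $2g_0$ crosscaps.
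\end{proof}

\begin{theorem}\label{thm:all}
Every closed PL manifold of dimension $d\geq3$ has a PL triangulation with no linear embedding in $\RR^{2d}$. In particular, this holds for the $d$-sphere.
\end{theorem}

\begin{proof}
Let $C\geq2$ be as in Theorem~\ref{thm:construction}(b), and take $M$ from Theorem~\ref{thm:main} with $\varepsilon=1/C$. Greedily choose at least $f_d(M)/C$ facets, no two of which share an edge. The complex $Y$ that they generate has no linear embedding in $\RR^{2d}$.

On the other hand, $Y$ has a PL embedding in $\RR^d$, as observed for such complexes by Lee and Nevo \cite{LN}. To see this, embed the incidence graph of the vertices and facets of $Y$ in $\RR^d$. Thicken the star of each facet node to a PL ball with the $d+1$ leaves on its boundary, so that different balls meet only in common leaves. Each ball is PL homeomorphic to a simplex whose vertices are these leaves. Thus $Y$ embeds in every PL $d$-manifold, and Theorem~\ref{thm:AP} completes the proof.
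\end{proof}

The manifolds constructed so far are far from having the minimum number of vertices. In dimension two, a separate counting argument shows that vertex-minimal triangulations can fail to embed as well.

\begin{theorem}\label{thm:neighbourly}
At most $\exp(O(n^2\ln\ln n))$ triangulated surfaces on $n$ labelled vertices embed linearly in $\RR^4$. Consequently, along an infinite sequence of values of $n$, almost all isomorphism types of neighbourly $n$-vertex surfaces have no linear embedding in $\RR^4$.
\end{theorem}

\begin{proof}
Fix $n$ points in general position in $\RR^4$. We first recall the usual sampling proof of a crossing inequality (compare \cite{AH}). Let $A$ be a family of $m\geq4n^2$ triangles on these points, with $c$ crossing pairs. Keep each point independently with probability $p=4n^2/m$, and delete one triangle from each surviving crossing pair. What remains is embedded. Taking expectations in Theorem~\ref{thm:Ad} gives $p^3m-p^6c\leq2p^2n^2$, so $c\geq m^4/(128n^6)$. If $n$ is large and $m\geq n^2\ln n$, some triangle of $A$ therefore crosses at least
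$$\frac{m^3}{64n^6}\geq\frac{m(\ln n)^2}{64n^2}$$
others.

We now use the method of Kleitman and Winston \cite{KW}. Let $I$ be a family of at most $n^2$ triangles with no crossing. Start with $A$ equal to the family of all triangles. While $|A|\geq n^2\ln n$, take the member of $A$ that crosses the most others in $A$, breaking ties in a fixed order. If it is not in $I$, delete it from $A$. If it is in $I$, record it, and delete from $A$ both it and all triangles that cross it.

Each recorded triangle reduces $|A|$ by a proportion at least $(\ln n)^2/(64n^2)$. Hence $O(n^2/\ln n)$ triangles are recorded, and there are $\exp(O(n^2))$ possible records. The record determines the final family $A$, which contains every unrecorded member of $I$. This leaves at most $(e\ln n)^{n^2}$ choices for $I$.

Crossings depend only on the order type, and a surface on $n$ vertices has fewer than $n^2$ triangles. Theorem~\ref{thm:GP} now gives the first claim. The second follows by comparison with Theorem~\ref{thm:GK}.
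\end{proof}

\subsection{Summary of known cases}

For a closed connected PL manifold $M$, let $\lambda(M)$ be the least $m$ such that every PL triangulation of $M$ embeds linearly in $\RR^m$.

\begin{center}
\begin{tabular}{|l|c|l|}
\hline
Manifold & $\lambda$ & Reference\\
\hline
$2$-sphere & $3$ & Steinitz\\
Torus & $3$ & \cite{ABE}\\
Projective plane & $4$ & \cite{BSd}\\
Any surface of sufficiently large genus & $5$ & Theorem~\ref{thm:surfaces}\\
Any manifold of dimension $d\geq3$ & $2d+1$ & Theorem~\ref{thm:all}\\
\hline
\end{tabular}
\end{center}

Only finitely many surfaces are left undecided by this table. Our construction is probabilistic and its constants are large, so it does not identify the smallest genus with $\lambda=5$.

\end{document}
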